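\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\sym}{sym}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathbb I}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\va}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\ot}{\otimes}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\allowdisplaybreaks

\begin{document}

\title[Non-uniqueness for viscoelastic flows]{Non-uniqueness of Leray--Hopf solutions for incompressible viscoelastic flows in two and three dimensions}
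\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the unforced incompressible viscoelastic equations are ill-posed in the energy class, already in the plane. Arbitrarily close to any smooth solution in $\R^2$ or $\R^3$, including the rest state, there is a continuum of Leray--Hopf solutions with a common initial datum. They satisfy the energy equality and all the structure conditions of the model. Their velocity gradient and their strain $F-\I$ are continuous in time with values in $L^p$, for any prescribed $p<\infty$. The range of $p$ is sharp: solutions with bounded deformation gradient and velocity in $L^\infty_tL^p_x$, $p>n$, are unique. Moreover, any finite collection of smooth compactly supported flows that start from rest and carry no angular momentum can be approximated by Leray--Hopf solutions issuing from one datum. The construction is a convex integration in the space of particle histories, built on an elastic microstructure that buckles at a prescribed time.
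\end{abstract}

\maketitle

\section{Introduction}

An incompressible viscoelastic fluid with Hookean elasticity is governed by the system \cite{LinLZ,LeiLZ}
\begin{equation}\label{VE}
\begin{cases}
\ u_t+u\cdot\na u-\mu\Delta u+\na P=\diver(FF^\top),\\
\ F_t+u\cdot\na F=\na u\,F,\\
\ \diver u=0,
\end{cases}
\end{equation}
which we consider in $\R^n$, $n=2,3$. Here $u$ is the velocity, $P$ the pressure, $F$ the deformation gradient and $\mu>0$ the viscosity. Since $F$ comes from a volume-preserving deformation, it is subject to the structure conditions
\begin{equation}\label{struct}
\det F=1,\qquad \diver F^\top=0,\qquad \pa_l\big(F^{lk}F^{ij}-F^{lj}F^{ik}\big)=0 .
\end{equation}
Smooth solutions that tend to $(0,\I)$ at infinity obey the energy law
\begin{equation}\label{energy}
\|u(t)\|_{L^2}^2+\|F(t)-\I\|_{L^2}^2+2\mu\int_0^t\|\na u\|_{L^2}^2\,ds=\|u_0\|_{L^2}^2+\|F_0-\I\|_{L^2}^2 .
\end{equation}

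Global classical solutions near equilibrium were obtained by Lin, Liu and Zhang \cite{LinLZ}, Lei and Zhou \cite{LZ}, Chen and Zhang \cite{CZ}, and Lei, Liu and Zhou \cite{LeiLZ}. Recently Wang, Xin, Yang and Yuan \cite{WXYY}, extending \cite{FZZ}, showed that a classical solution persists as long as $F$ is bounded and, if $n=3$, a Serrin norm is finite. They used this to construct global solutions with large velocity oscillations. Hu and Lin \cite{HL} studied planar weak solutions with bounded, discontinuous $F$. As observed in \cite{WXYY}, uniqueness in their class was left open. Weak--strong uniqueness is due to Hu and Wu \cite{HW}.

The problem behind these works is whether \eqref{VE} is well-posed for general data, and in particular in the class given by \eqref{energy}; see the survey \cite{HLL}. For the Navier--Stokes equations the following is known.
\begin{itemize}
\item Leray--Hopf solutions are unique if $n=2$ \cite{LP}, and under a Serrin condition if $n=3$ \cite{Se}.
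\item For $n=3$, uniqueness fails for distributional solutions of finite kinetic energy (Buckmaster and Vicol \cite{BV}) and for Leray--Hopf solutions with a force (Albritton, Bru\'e and Colombo \cite{ABC}, building on Vishik \cite{V}).
\item Unforced three-dimensional Leray--Hopf examples are given in the recent preprints \cite{HWY,HQSZ}.
\end{itemize}
These examples do not transfer to \eqref{VE}, because $\det F=1$ forbids switching the elastic stress off. For models of Oldroyd type, convex integration has been carried out by Chen and Liu \cite{CL} in the hypoviscous case, and by Li, Qu, Zeng and Zhang \cite{LQZZ} in the compressible case. Both works are three-dimensional, and neither treats Leray--Hopf solutions of \eqref{VE}.

We prove that Leray--Hopf solutions of \eqref{VE} are not unique. This happens without any force, in the plane as well as in space, arbitrarily near equilibrium, and for velocities far inside the Serrin class. We also prove that a bound on $F$ restores uniqueness.

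\medskip
\textbf{Notations and conventions}. We write $(v\ot w)_{ij}=v_iw_j$, $v^{\ot2}=v\ot v$, $(\na v)_{ij}=\pa_jv_i$ and $(\diver M)_i=\pa_jM_{ij}$. The symmetric and trace-free parts of $M$ are $\sym M$ and $M^\circ$, and $\mathbb S_0$ is the space of symmetric trace-free matrices. The orthogonal projection onto $\xi^\perp$ is $\Pi_\xi$, and $\cP$ is the Helmholtz projection. For a function of $t$ alone, a dot is the derivative and $\|\cdot\|_m$ is the $C^m$ norm. All constants may depend on $\mu$ and $T$. A solution of \eqref{VE}--\eqref{struct} is called \emph{smooth} if $(u,F-\I)\in C([0,T];H^m)$ for every $m$.

\begin{Definition}
A \emph{Leray--Hopf solution} on $[0,T]$ is a pair with $(u,F-\I)\in C_w([0,T];L^2)$ and $\na u\in L^2(0,T;L^2)$ that solves \eqref{VE} in distributions and, for every $t$, satisfies \eqref{struct} and \eqref{energy} with $\le$ in place of $=$.
\end{Definition}

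Our main result is the following.

\begin{Theorem}[\textbf{Non-uniqueness}]\label{th1}
Let $n=2$ or $3$, $0<T<\infty$, $n<p<\infty$ and $\va>0$. Let $(\bar u,\bar F)$ be a smooth solution on $[0,T]$, for instance $(0,\I)$. Let $B$ be an open ball and $B_t$ its image under the flow of $\bar u$. Then there are an initial datum $(u_0,F_0)$ and a continuum of Leray--Hopf solutions $(u,F)$ on $[0,T]$ with this datum, each having the following properties.
\begin{enumerate}
\item[(i)] $(u,F)=(\bar u,\bar F)$ outside $B_t$, and
\[
\|u-\bar u\|_{C([0,T];W^{1,p})}+\|F-\bar F\|_{C([0,T];L^p)}<\va .
\]
\item[(ii)] The energy equality \eqref{energy} holds for every $t\in[0,T]$.
\item[(iii)] There are measure-preserving homeomorphisms $X(t)$ of $\R^n$ with $\pa_tX=u\circ X$ and $\na X=F\circ X$.
\end{enumerate}
For every $t_0\in(0,T]$, a continuum of these solutions are pairwise distinct on $[0,t_0]$.
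\end{Theorem}

\begin{Remark}
Every smooth datum satisfying \eqref{struct} generates a smooth solution for a short time \cite{LinLZ,LeiLZ}. Hence the data from which uniqueness fails instantly are dense, in the energy norm, in the closure of the smooth data. For the Euler equations a statement of this kind is due to Sz\'ekelyhidi and Wiedemann \cite{SW}.
\end{Remark}

\begin{Remark}
The velocities in Theorem \ref{th1} are bounded and H\"older continuous in $x$, with exponent as close to $1$ as we wish. For a Newtonian fluid this would imply uniqueness, so the mechanism is elastic. The datum is not smooth, and it depends on $p$ and $T$. We make no claim about blow-up of classical solutions.
\end{Remark}

Solutions with a common datum need not stay close to one another.

\begin{Theorem}[\textbf{Flexibility}]\label{th2}
Let $n,T,p,\va,B$ be as above. Let $v^\al=\diver V^\al$, $1\le\al\le K$, be divergence-free fields, where $V^\al\in C_c^\infty((0,\infty)\times B)$ are symmetric matrix fields. Then there are Leray--Hopf solutions $(u^\al,F^\al)$ on $[0,T]$, all with the same initial datum, such that
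\[
\|u^\al-v^\al\|_{L^\infty((0,T)\times\R^n)}<\va,\qquad 1\le\al\le K .
\]
They equal $(0,\I)$ outside $B$, satisfy \emph{(ii)} and \emph{(iii)}, and $(u^\al,F^\al-\I)\in C([0,T];W^{1,p}\times L^p)$.
\end{Theorem}

The form $v^\al=\diver V^\al$ expresses only the vanishing of total momentum and angular momentum. The last result shows that Theorem \ref{th1} fails for $p=\infty$.

\begin{Theorem}[\textbf{Uniqueness Criterion}]\label{th3}
Let $n=2$ or $3$ and $p>n$. For a given initial datum there is at most one Leray--Hopf solution on $[0,T]$ with
\begin{equation}\label{class}
F\in L^\infty((0,T)\times\R^n),\qquad u\in L^\infty(0,T;L^p).
\end{equation}
\end{Theorem}

\begin{Remark}
Neither smallness nor continuity of $F$ is assumed, so the theorem covers the class in which Hu and Lin \cite{HL} work. Thus the norm $\|F\|_{L^\infty}$, which governs continuation in \cite{WXYY}, is also the exact threshold for uniqueness on the Lebesgue scale. The picture is that of Yudovich \cite{Y} and Vishik \cite{V} for the planar Euler equations, with $F$ in place of the vorticity and with no force.
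\end{Remark}

\emph{Comments on the proofs of Theorems \ref{th1} and \ref{th2}.}
We construct several approximate solutions at once, all equal near $t=0$. To each fluid particle we attach its whole history of deformation and stress. The error is the part $R$ of the stress that the constitutive law does not account for. We remove it by oscillations in the Lagrangian label, which leave the balance of momentum exact.

The main ingredient is a three-fold laminate that we call a \emph{switch}. It stores an elastic stress of size $S\gg1$ and satisfies the constitutive law exactly. To leading order, its two internal shears follow a fast gradient flow with one saddle and two minima. At the saddle the switch pulls strongly in one direction, and after it has fallen into a minimum most of this pull is gone. Because the saddle is unstable, the time of the fall can be chosen separately for each solution by an exponentially small change of the ambient stress. We pay for this change by setting aside an exponentially small volume, which is treated at a later stage. In this way the cause of the branching moves to ever smaller sets and disappears in the limit.

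Switches with suitably distributed falling times reproduce any history $R(t)$, and they occupy a volume fraction of order $|R|/S$. Each switch varies on the time scale $1/S$, but their average does not. So the new error is much smaller than $R$ and has almost the same frequency in time. This is what allows us to reach every $p<\infty$.

The use of laminates follows M\"uller and \v Sver\'ak \cite{MS} and Kirchheim \cite{K}, and unbounded laminates go back to Faraco \cite{F} and Conti, Faraco and Maggi \cite{CFM}. Localizing waves by potentials, and obtaining admissible solutions from specially prepared data, are ideas of De Lellis and Sz\'ekelyhidi \cite{DS1,DS2}. It is classical that composites of stable elastic materials may buckle \cite{GMT}. The switch and its use appear to be new.

\emph{Comments on the proof of Theorem \ref{th3}.}
The effective viscous flux of \cite{HL,WXYY} shows that $\na u$ and $P$ are exponentially integrable. We compare two solutions along their own trajectories, as Danchin and Mucha \cite{DM} do for fluids with discontinuous density. A second-order variant of Yudovich's argument closes the estimate.

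Section \ref{sec2} introduces laminates of histories and realizes them by flows. Theorems \ref{th1} and \ref{th2} are proved in Section \ref{sec3}, and Theorem \ref{th3} in Section \ref{sec4}.

\section{Preliminaries}\label{sec2}

\subsection{States and laminates}
Fix $T>0$ and a finite set $\mathcal A$. For $0<r\le1$ let $I_r=[-r,T+r]$. A \emph{family} on $I_r$ is a collection $(g^\al)_{\al\in\mathcal A}$ of smooth functions, its \emph{members}, which coincide for $t\in[-r,r]$. The restriction of a family to $I_{r'}$, $r'<r$, is again a family. We usually suppress $\al$, and norms are maxima over $\al$. No constant below depends on $\mathcal A$ or $r$. We use freely the interpolation inequality $\|g\|_i\le C_m\|g\|_0^{1-i/m}\|g\|_m^{i/m}$.

\begin{Definition}
A \emph{state} is a family $z=(F,\Sigma)$ with values in $SL_n\times\mathbb S_0$. Its \emph{residual} is
\[
R=R(z)=\Sigma-\cT[F],\qquad\text{where}\quad \cT[F]=\big(2\mu\sym(\dot FF^{-1})+FF^\top\big)^\circ .
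\]
The state is \emph{exact} if $R=0$. We put $\|z\|_m=\|F\|_m+\|R\|_m$, and $z+E=(F,\Sigma+E)$ for a family $E$ with values in $\mathbb S_0$. The set of states on $I_r$, with the $C^\infty$ topology, is denoted by $\cZ_r$.
\end{Definition}

Let $k$ be a constant unit vector, $\eta(t)\perp k$, $F'=F(\I+\eta\ot k)$ and $\xi=F^{-\top}k$. Then $\det F'=1$, $F'^{-\top}k=\xi$ and $\dot F'F'^{-1}=\dot FF^{-1}+F\dot\eta\ot\xi$. Consequently
\begin{gather}
\cT[F']=\cT[F]+\big(2\sym(\mu F\dot\eta\ot\xi+F\eta\ot Fk)+(F\eta)^{\ot2}\big)^\circ,\label{expand}\\
\Pi_\xi\big(\cT[F']-\cT[F]\big)\xi=F\big(\mu|\xi|^2\dot\eta+\eta\big).\label{traction}
\end{gather}

\begin{Definition}
A \emph{wave} consists of a unit vector $k$, independent of $t$ and $\al$, and families $\eta(t)\in\R^n$, $A(t)=A(t)^\top$ with $\eta\cdot k=0$ and $Ak=0$. It defines a line through each state $z$,
\[
z_\lambda=\big(F(\I+\lambda\eta\ot k),\ \Sigma+\lambda(FAF^\top)^\circ\big),\qquad\lambda\in\R .
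\]
A \emph{splitting} replaces $z$ by $z_{\lambda_1}$ and $z_{\lambda_2}$ with positive weights $\pi^1,\pi^2$, where $\pi^1+\pi^2=1$ and $\pi^1\lambda_1+\pi^2\lambda_2=0$. A \emph{laminate} of $z$ is a finite binary tree of splittings with root $z$. Its \emph{leaves} $z_i$ carry the product weights $\pi_i$.
\end{Definition}

The waves and numbers of a laminate can be applied to any other root $z'$. The resulting leaves $z_i[z']$ depend continuously on $z'$.

We call two states \emph{$k$-compatible} if
\begin{equation}\label{compat}
F'=F(\I+\eta\ot k)\ \text{ with }\eta\perp k,\qquad \Pi_\xi(\Sigma'-\Sigma)\xi=0 .
\end{equation}
This is an equivalence relation whose classes are affine spaces. If $(\Sigma'-\Sigma)\xi=c\,\xi$, then $A=F^{-1}(\Sigma'-\Sigma-c\I)F^{-\top}$ defines a wave joining the two states. Therefore a convex combination of two $k$-compatible states can be split into them.

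At the price of a small weight, the stress can be changed at will.

\begin{Lemma}\label{shift}
Let $z\in\cZ_r$, let $E$ be a family with values in $\mathbb S_0$, and let $0<\lambda<1$. Then $z$ has a laminate with one leaf $z+E$, whose other leaves have total weight at most $6\lambda$ and are of the form $z+E'$ with $\|E'\|_m\le C_m\lambda^{-1}\|F\|_m^{2n}\|E\|_m$.
\end{Lemma}

\begin{proof}
Write $F^{-1}EF^{-\top}=\sum_{l\le6}c_l(t)d_l^{\ot2}$ with fixed vectors $d_l$. For each $l$ in turn, use the wave with $k\perp d_l$, $\eta=0$ and $A=c_ld_l^{\ot2}$. Split with the values $1$ and $1-1/\lambda$ and the weights $1-\lambda$ and $\lambda$, and continue with the first of the two states.
\end{proof}

\subsection{Realization of laminates by flows}
A \emph{motion} on $I_r$ is a family $(X,\Sigma)$ in which $X(t,\cdot)$ is a diffeomorphism of $\R^n$ with $\det\na X=1$ and $\Sigma(t,x)\in\mathbb S_0$, both smooth in all variables. Its velocity, deformation gradient and force are
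\[
u=X_t\circ X^{-1},\qquad F=\na X\circ X^{-1},\qquad u_t+\diver(u\ot u-\Sigma).
\]
The last two equations of \eqref{VE} and the conditions \eqref{struct} hold automatically. The particle with label $a$ has the state
\[
z(a)=\big(\na X(\cdot,a),\ \Sigma(\cdot,X(\cdot,a))\big).
\]
If the force is a gradient, then
\begin{equation}\label{approx}
u_t+u\cdot\na u-\mu\Delta u+\na P=\diver(FF^\top+R),
\end{equation}
where $R(t,X(t,a))$ is the residual of $z(a)$.

Let $U$ be a bounded open set of labels. A \emph{modification in $U$} is a motion $(X',\Sigma')$ such that $X'(\cdot,a)=X(\cdot,a)$ and $z'(a)=z(a)$ for $a$ outside a compact subset of $U$, and whose force differs from that of $(X,\Sigma)$ by a gradient. We shall obtain modifications from the formulas
\begin{equation}\label{modif}
\begin{gathered}
u'=u+w,\qquad w=\Delta V,\\
\Sigma'=\Sigma+\big(K+2\sym\na V_t+u\ot w+w\ot u+w\ot w\big)^\circ .
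\end{gathered}
\end{equation}
If $\diver V=0$, $K=K^\top$ and $\diver K=0$, they change the force by a gradient only.

\begin{Lemma}\label{local}
Let a motion on $I_r$, a bounded open set $U$ and a laminate be given. Let $\Phi:\overline U\times\cZ_r\to[0,\infty)$ be upper semicontinuous. For each $\va_0>0$ there is a modification in $U$ with $\|u'-u\|_{L^\infty}\le\va_0$ and
\[
\int_U\Phi(a,z'(a))\,da\le\int_U\sum_i\pi_i\Phi\big(a,z_i[z(a)]\big)\,da+\va_0 .
\]
\end{Lemma}

\begin{proof}
\emph{Step 1: one wave.} Let $(k,\eta,A)$ be a wave and $\chi\in C_c^\infty(U;[0,1])$. Let $h$ be smooth and $1$-periodic with mean zero, and let $h_j$ be its $j$-th periodic primitive of mean zero. We construct modifications, depending on $\va>0$, such that as $\va\to0$
\begin{equation}\label{onewave}
\|u'-u\|_{L^\infty}\to0,\qquad z'(a)-z(a)_{\chi(a)h(k\cdot a/\va)}\to0\ \text{ in }C^\infty(I_r),\text{ uniformly in }a .
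\end{equation}
In this step $O(\va^j)$ stands for $\va^jg(\va,t,a,k\cdot a/\va)$, with $g$ smooth up to $\va=0$ and periodic in its last argument. We regard functions of $(t,a)$ as functions of $(t,x)$ through $x=X(t,a)$, and evaluate $h_j$ at $k\cdot a/\va$. Note that $\na_x(k\cdot a)=\xi$. Put $v=F\dot\eta$ and $Q=FAF^\top$, so that $v\cdot\xi=0$ and $Q\xi=0$. With derivatives taken in $x$, define
\begin{align*}
V&=\diver\big(\va^4\chi h_4|\xi|^{-4}(v\ot\xi-\xi\ot v)\big),\\
K_{ij}&=\pa_l\pa_m\big(\va^2\chi h_2|\xi|^{-4}(Q_{ij}\xi_l\xi_m-Q_{im}\xi_l\xi_j-Q_{lj}\xi_i\xi_m+Q_{lm}\xi_i\xi_j)\big).
\end{align*}
Then $\diver V=0$, $K=K^\top$ and $\diver K=0$. Formula \eqref{modif} gives $w=\va\chi h_1v+O(\va^2)$ and $\Sigma'=\Sigma+\chi hQ^\circ+O(\va)$.

Let $X'=X\circ\Psi$. Here $\Psi(-r)$ is the time-one map of the field $\diver_a\big(\va^2\chi h_2(\eta\ot k-k\ot\eta)\big)$, with $\eta$ frozen at $t=-r$, and for $t\ge-r$ the map $\Psi$ follows the field $(F^{-1}w)\circ X$. Both fields are divergence-free and supported in $\operatorname{supp}\chi$. So $X'$ preserves volume and has velocity $u'$, and its members coincide for $t\le r$.

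The two fields equal $\va\chi h_1\eta(-r)+O(\va^2)$ and $\va\chi h_1\dot\eta+O(\va^2)$, and their leading terms are orthogonal to $k$. In the unknowns $(\Psi,k\cdot\Psi/\va)$, the right-hand sides of the differential equations are therefore smooth in $\va$ and vanish at $\va=0$. Smooth dependence on parameters yields $\Psi=a+\va\chi h_1\eta(t)+O(\va^2)$. Hence $\na\Psi=\I+\chi h\,\eta\ot k+O(\va)$ and $k\cdot\Psi/\va=k\cdot a/\va+O(\va)$, and \eqref{onewave} follows.

\emph{Step 2: induction on the depth of the tree.} Let the first splitting have values $\lambda_1<0<\lambda_2$ and weights $\pi^1,\pi^2$. Let $\Phi_j(a,z)$ be the mean of $\Phi(a,\cdot)$ over the leaves of the $j$-th subtree applied to $z$. It is upper semicontinuous. Choose $h$ with values in $[\lambda_1,\lambda_2]$, equal to $\lambda_j$ on an interval of length slightly less than $\pi^j$. Choose $\chi=1$ on an open set of almost full measure in $U$. Let $U_j^\va$ be the part of this set where $k\cdot a/\va$ lies, modulo $1$, in the interior of the $j$-th interval.

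The set $\{(a,z(a)_\lambda):a\in\overline U,\ \lambda_1\le\lambda\le\lambda_2\}$ is compact, so $\Phi,\Phi_1,\Phi_2$ are bounded near it, independently of $h$ and $\chi$. Thus $U\setminus(U_1^\va\cup U_2^\va)$ contributes as little as we wish. Near this compact set, $\Phi_j$ is a decreasing limit of bounded Lipschitz functions. By \eqref{onewave} and periodic averaging,
\[
\limsup_{\va\to0}\int_{U_j^\va}\Phi_j(a,z'(a))\,da\le\pi^j\int_U\Phi_j\big(a,z(a)_{\lambda_j}\big)\,da .
\]
Fix a small $\va$ and apply the induction hypothesis in the disjoint open sets $U_1^\va$ and $U_2^\va$.
\end{proof}

\section{Non-uniqueness}\label{sec3}

The core of the proof is the following statement about a single particle.

\begin{Proposition}\label{key}
Let $1\le p<\infty$. There are a constant $C_p$ and upper semicontinuous functions $\cC_r:\cZ_r\to[0,\infty)$, $0<r\le1$, with the following properties.
\begin{enumerate}
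\item[(i)] $\|R(z)\|_0^2\le\cC_r(z)$, and $\cC_r(z)=0$ if $z$ is exact. Repeating members of $z$ does not change $\cC_r(z)$.
\item[(ii)] If $\cC_r(z)<c$ and $\va>0$, then the restriction of $z$ to $I_{r/2}$ has a laminate with
\[
\sum_i\pi_i\|F_i-F\|_1^p\le C_p\,c,\qquad\sum_i\pi_i\,\cC_{r/2}(z_i)<\va .
\]
\end{enumerate}
\end{Proposition}

It is deduced from Lemmas \ref{alg}--\ref{step} at the end of Subsection \ref{sub33}.

\subsection{The switch}
A \emph{frame} is an orthonormal basis $e_1,\dots,e_n$ together with a vector $k=\sqrt{1-\theta^2}\,e_1+\theta e_2$, where $0<\theta<1$. Fix a frame, a state $z=(F,\Sigma)$ and $S\ge1$. The unknowns of the switch are two shears $y=(\eta,\zeta)\in k^\perp\times e_1^\perp$ and two strengths $b=(b_1,b_2)\in(0,\infty)^2$. Put
\begin{gather*}
G=F(\I+\eta\ot k),\qquad G_\pm=G(\I\pm\zeta\ot e_1),\qquad\xi=F^{-\top}k,\qquad\xi'=G^{-\top}e_1,\\
g_1=G_+e_1,\qquad g_2=Ge_2=G_-e_2,\qquad\Theta=\big(b_1g_1^{\ot2}+b_2g_2^{\ot2}\big)^\circ,
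\end{gather*}
and
\begin{equation}\label{hatz}
\hat z=\big(G,\ \cT[G]+((G\zeta)^{\ot2})^\circ+S\Theta\big).
\end{equation}
The equations of the switch are
\begin{gather}
F\big(\mu|\xi|^2\dot\eta+\eta\big)=\Pi_\xi\big(R-(G\zeta)^{\ot2}-S\Theta\big)\xi,\label{eqeta}\\
G\big(\mu|\xi'|^2\dot\zeta+\zeta\big)=-Sb_1\Pi_{\xi'}g_1,\label{eqzeta}\\
\mu|G_+^{-\top}e_2|^2\,\dot b_1=-2b_1,\qquad\mu|\xi'|^2\,\dot b_2=-2b_2 .\label{eqb}
\end{gather}

\begin{Lemma}\label{alg}
Let the family $(y,b)$ solve \eqref{eqzeta} and \eqref{eqb}. Then $\hat z$ has a laminate with four exact leaves, whose deformations are
\[
G_+\big(\I\pm\sqrt{2Sb_1}\,e_1\ot e_2\big),\qquad G_-\big(\I\pm\sqrt{2Sb_2}\,e_2\ot e_1\big).
\]
Let $e$ be the left side of \eqref{eqeta} minus its right side, and $E=2|\xi|^{-2}\sym(e\ot\xi)$. Then $\hat z-E$ is $k$-compatible with $z$.
\end{Lemma}

\begin{proof}
By \eqref{traction} and \eqref{eqb}, the first two exact states are $e_2$-compatible and the last two are $e_1$-compatible. By \eqref{expand}, the midpoints of the two pairs are
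\[
\big(G_+,\ \cT[G_+]+2Sb_1(g_1^{\ot2})^\circ\big),\qquad\big(G_-,\ \cT[G_-]+2Sb_2(g_2^{\ot2})^\circ\big),
\]
and the midpoint of these is $\hat z$. Since $g_1\cdot\xi'=1$ and $g_2\cdot\xi'=0$, equation \eqref{eqzeta} says that these two midpoints are $e_1$-compatible. Finally, if $\hat\Sigma$ is the stress of $\hat z$, then \eqref{traction} gives $\Pi_\xi(\hat\Sigma-\Sigma)\xi=e=E\xi$.
\end{proof}

The system \eqref{eqeta}--\eqref{eqb} has the form
\begin{equation}\label{ODE}
S^{-1}\dot y=f_0(F,b,y)+S^{-1}f_1(F,R,y),\qquad\dot b=f_2(F,b,y),
\end{equation}
where the $f_i$ are smooth and $f_1$ is affine in $R$. Let $W=\frac12(b_1|g_1|^2+b_2|g_2|^2)$. Its variation in $y$ is $\de W=F\de\eta\cdot\Theta\xi+b_1g_1\cdot G\de\zeta$. Hence $-f_0$ is the gradient of $W$ in the metric $\mu|\xi|^2|F\de\eta|^2+\mu|\xi'|^2|G\de\zeta|^2$.

We now find the critical points of $W$. If $n=3$, let $q=|Fe_3|$ and $\nu_3=Fe_3/q$. If $n=2$, let $q=1$ and omit $\nu_3$ and $\gamma'$ below. Let $\nu_2=\xi/|\xi|$, and choose $\nu_1$ so that $\nu_1,\dots,\nu_n$ is a positive orthonormal basis. Then
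\[
g_2=Fe_2+\theta F\eta=\gamma\nu_1+d\nu_2+\gamma'\nu_3,\qquad d=\theta/|\xi|,
\]
and $(\gamma,\gamma')$ are affine coordinates for $\eta$. With $\Lambda=\gamma^2+d^2$ we have $|\xi'|^2=q^2\Lambda$. Moreover
\[
g_1=|\xi'|^{-2}\xi'+G(\zeta-\zeta_*),\qquad\zeta_*=-G^{-1}\Pi_{\xi'}Ge_1\in e_1^\perp ,
\]
and the two terms in $g_1$ are orthogonal. Therefore
\[
2W=b_1\Big(\frac1{q^2\Lambda}+|G(\zeta-\zeta_*)|^2\Big)+b_2\big(\Lambda+\gamma'^2\big).
\]
Let $\kappa=\sqrt{b_1/b_2}$ and suppose that $qd^2<\kappa$. Then $W$ is proper and has exactly three critical points, all nondegenerate and all with $\zeta=\zeta_*$ and $\gamma'=0$. One is a saddle $y_-$ of index one, at $\gamma=0$. The other two are minima, at $q\Lambda=\kappa$. At each critical point $g_1$, $g_2$ and $\nu_3$ are mutually orthogonal, so $|G_+^{-\top}e_2|^2=1/\Lambda$, and \eqref{eqb} reads
\begin{equation}\label{slow}
\mu\dot b_1=-2\Lambda b_1,\qquad\mu\dot b_2=-2b_2/(q^2\Lambda).
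\end{equation}
The values of $\Theta$ at the saddle and at the minima are, respectively,
\[
\Theta_-=\Big(\frac{b_1}{q^2d^2}\,\nu_1^{\ot2}+b_2d^2\nu_2^{\ot2}\Big)^\circ,\qquad
\Theta_+=\frac{\sqrt{b_1b_2}}q\big(\nu_1^{\ot2}+\nu_2^{\ot2}\big)^\circ .
\]

Assume that $\|F\|_1\le L$, and that $\theta$ is so small that $qd^2\le\frac12$ for all matrices in $SL_n$ of norm at most $L$. Given a starting time $t_-$ and a falling time $s\ge t_-$, let $\bar b(t,s)$ solve \eqref{slow} with $\bar b=(1,1)$ at $t=t_-$, where $\Lambda=d^2$ for $t<s$ and $\Lambda=\kappa/q$ for $t>s$. Since
\[
\mu q\,\dot\kappa/\kappa=(q\Lambda)^{-1}-q\Lambda,
\]
$\kappa$ increases until time $s$ and then relaxes towards $1$. Thus $c(L,\theta)\le\bar b_2\le\bar b_1\le1$, and the three critical points exist at all times. The \emph{limit stress} $\bar\Theta(t,s)$ is $\Theta_-$ for $t<s$ and $\Theta_+$ for $t>s$, evaluated at $(F(t),\bar b(t,s))$. It is a Lipschitz function of the history $F$ in the supremum norm.

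The next lemma shows that limit stresses generate every residual. We call smooth functions $\rho^\al\ge0$ on $\R$ \emph{$r$-balanced} if $\rho^\al|_{(-\infty,r]}$ and $\int\rho^\al>0$ do not depend on $\al$.

\begin{Lemma}\label{dens}
For each $L\ge2$ there are $J=J(L)$ frames as above with the following property. Let $z\in\cZ_r$, $m\ge2$, $\de>0$ and $\Omega^{-1}\le\tau<r'\le r$, with
\[
\|F\|_1\le L,\qquad\|F\|_m\le\Omega^m,\qquad\|R\|_0\le\de,\qquad\|R\|_m\le\de\Omega^m .
\]
Let $\bar\Theta_j$ be the limit stress of the $j$-th frame, with any starting time in $[-r,-r']$. Then there are $r$-balanced functions $\rho_j$, supported in $I_{r'}$, such that
\begin{equation}\label{represent}
\sum_{j=1}^J\int\bar\Theta_j(t,s)\rho_j(s)\,ds=R(t)\ \text{ on }I_{r'-\tau},\qquad\|\rho_j\|_i\le C(L,m)\,\de\,\Omega^{i+2}\ \text{ for }i<m .
\end{equation}
\end{Lemma}

\begin{proof}
The matrix $\Xi(F)=q^{-2}|\xi|^2(\nu_1^{\ot2})^\circ$ depends on the frame only through $k$ and $e_3$. For a given $F$, any positive orthonormal basis $(\nu_i)$ is obtained by taking $k\parallel F^\top\nu_2$ and $e_3\parallel F^{-1}\nu_3$. The convex hull of the matrices $(\nu^{\ot2})^\circ$, $|\nu|=1$, is a neighbourhood of $0$ in $\mathbb S_0$. By compactness, finitely many choices of $(k,e_3)$ ensure that $0$ is interior to the convex hull of $\Xi_1(F),\dots,\Xi_J(F)$ whenever $|F|\le L$. A partition of unity then gives numbers $c^0_j(F)>0$ and linear forms $\mathcal L_j(F)$, smooth in $F$, with
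\[
\sum_jc_j^0\,\Xi_j=0,\qquad\sum_j(\mathcal L_jE)\,\Xi_j=E\quad\text{for }E\in\mathbb S_0 .
\]
The common value of $\theta$ is still to be chosen.

Write $\bar\Theta_j=\theta^{-2}\Xi_j+K_j^-(t)$ for $t<s$, and $\bar\Theta_j=K_j^+(t,s)$ for $t>s$. For $t<s$, \eqref{slow} gives $\pa_t\bar b_1=O(\theta^2)$ and $d^2\pa_t\bar b_2=O(1)$. For $t>s$ it gives $\mu q\,\pa_t\sqrt{\bar b_1\bar b_2}=-(\bar b_1+\bar b_2)$. Hence
\begin{equation}\label{Kbound}
|K_j^\pm|+|\pa_tK_j^\pm|\le C(L),\qquad\text{uniformly in }\theta .
\end{equation}
Let $\chi_-$ increase from $0$ to $1$ on $[-r',-r'+\tau]$, and let $\chi_+$ decrease from $1$ to $0$ on $[T+r'-\tau,T+r']$, with $\|\chi_\pm\|_i\le C_i\Omega^i$. We look for $\rho_j=-\theta^2\chi_-\,(\chi_+c_j)^{\boldsymbol\cdot}$ with $c_j$ positive and decreasing on $I_{r'}$. On $I_{r'-\tau}$ we have $\int_t^\infty\rho_j=\theta^2c_j(t)$, and the required identity becomes $\sum_jc_j\Xi_j+\theta^2\mathcal Kc=R$, where
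\[
\mathcal Kc(t)=\sum_j\Big(K_j^-(t)c_j(t)-\int_{-r'}^tK_j^+(t,s)\chi_-(s)\dot c_j(s)\,ds\Big).
\]
It suffices to solve on $I_{r'}$ the equations
\begin{equation}\label{fixed}
c_j=M_0e^{-\lambda t}c_j^0(F)+\mathcal L_j(F)\big(R-\theta^2\mathcal Kc\big),\qquad1\le j\le J .
\end{equation}
Choose $\lambda=\lambda(L)$ so that $e^{-\lambda t}c_j^0(F(t))$ and minus its derivative are at least $c(L)>0$. By \eqref{Kbound}, the norm of $\mathcal K$ on $C^1$ is at most $C(L)$. So for small $\theta$, \eqref{fixed} has a unique solution in $C^1$, and
\[
\|c-M_0e^{-\lambda t}c^0(F)\|_1\le C(L)\big(\|R\|_1+\theta^2M_0\big).
\]
Fix $\theta=\theta(L)$ small, and $M_0=C(L,m)\de\Omega$ with a large constant. Then $c_j>0>\dot c_j$.

Equation \eqref{fixed} is causal, so the members of $c$ coincide for $t\le r$. As $\int\rho_j=\int_{-\infty}^0\rho_j+\theta^2c_j(0)$, the $\rho_j$ are $r$-balanced.

Finally, differentiate \eqref{fixed} $i\ge2$ times. On the right, $c^{(i)}$ appears only with the coefficients $\theta^2\mathcal L_l(K_j^--\chi_-K_j^+(t,t))$, which are small independently of $i$. Thus $c$ is smooth. The derivatives of order $i\le m$ of $F$, $K_j^\pm$ and $R/\de$ are $O(\Omega^i)$. Induction gives $\|c\|_i\le CM_0\Omega^i$ for $i\le m$, and the bound on $\rho_j$ follows.
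\end{proof}

\subsection{Switches that fall at a prescribed time}
In this subsection we fix $L$, $m\ge2$ and one of the frames of Lemma \ref{dens}. Constants may depend on these, and $S$ is large in terms of them. We assume that $z\in\cZ_r$ satisfies
\begin{equation}\label{H}
\|F\|_1\le L,\qquad\|R\|_0\le S^{1/2},\qquad\|z\|_m\le\Omega^m,\qquad 3/r<1/\tau\le\Omega\le S^{1/20}.
\end{equation}
In particular $\|F\|_i+S^{-1/2}\|R\|_i\le C\Omega^i$ for $i\le m$. The starting time is $t_-=-r$.

Freeze $(F,b)$ for a moment. The Hessian of $W$ at $y_-$ is positive on $\{\de\gamma=0\}$, so exactly one branch of the unstable manifold of $y_-$ leaves in the direction of increasing $\gamma$. Since $f_0$ is a gradient field and $W$ is proper, this branch converges to one of the minima, which we call $y_+$. Parametrize the branch as $\Gamma(\sigma)$, $\sigma\in\R$, with
\[
\Gamma'=f_0(\Gamma),\qquad\mathcal W(\Gamma(0))=0,\qquad\text{where}\quad\mathcal W=W-\tfrac12\big(W(y_-)+W(y_+)\big).
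\]
The saddle is hyperbolic and $y_+$ is a sink. Hence $y_\pm$ are smooth in $(F,b)$, and $\Gamma$ is continuous in $(F,b)$. Moreover $\Gamma\to y_\pm$ exponentially as $\sigma\to\pm\infty$, uniformly on compact sets of parameters.

\begin{Lemma}\label{fall}
Assume \eqref{H}. For each member $\al$ and each $s\in I_{r-3\tau}$, system \eqref{ODE} has a solution $(y,b)(t,s)$ on $I_r$, smooth in $(t,s)$, with the following properties.
\begin{enumerate}
\item[(a)] $|b-\bar b|\le CS^{-1/2}$, and $|y-y_\pm(F,\bar b)|\le C(S^{-1/2}+e^{-cS|t-s|})$ for $\pm(t-s)\ge0$.
\item[(b)] $|(\pa_t+\pa_s)^i(y,b)|\le C\Omega^i$ for $t\in I_{r-\tau}$ and $i\le m$.
\item[(c)] Consider two members with falling times $s$ and $s'$. If $s=s'\le r-\tau$, or if $s,s'>r-\tau$, then their solutions differ by at most $Ce^{-S^{1/3}}$ on $[-r,r-2\tau]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $y_\pm(t)=y_\pm(F(t),\bar b(t,s))$. Let $\Pi^{\rm st}$ be the stable spectral projection of $\pa_yf_0$ at $y_-(-r)$. Its kernel is a line. We solve \eqref{ODE} under the conditions
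\begin{equation}\label{BC}
b(-r)=(1,1),\qquad\Pi^{\rm st}\big(y(-r)-y_-(-r)\big)=0,\qquad\mathcal W(F,b,y)\big|_{t=s}=0 ,
\end{equation}
whose number equals the dimension of the system.

Let $\Gamma$ correspond to the parameters at $t=s$, and set
\[
\bar y(t)=y_\pm(t)+\Gamma(S(t-s))-y_\pm(s)\qquad\text{for }\pm(t-s)\ge0 .
\]
The functions $F$ and $\bar b$ are uniformly Lipschitz, and $|t-s|e^{-cS|t-s|}\le C/S$. So $(\bar y,\bar b)$ satisfies the first equation of \eqref{ODE} up to $O(S^{-1/2})$ in $L^\infty$, the second up to $O(S^{-1})$ in $L^1$, and \eqref{BC} up to $O(e^{-cS\tau})$.

\emph{Step 1: the fast linear equation.} Let $A(t)$ and $l$ be within $O(S^{-1/2})$ of $\pa_yf_0(F,\bar b,\bar y)$ and $\pa_yW(\Gamma(0))$, respectively. We claim that for Lipschitz functions $v$ on $[-r,t_1]$,
\begin{equation}\label{fast}
\|v\|_{L^\infty}\le C\big(\|S^{-1}\dot v-Av\|_{L^\infty}+|\Pi^{\rm st}v(-r)|+|\mathfrak e(v)|\big)
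\end{equation}
in each of two cases: $t_1\ge s$ and $\mathfrak e(v)=l\cdot v(s)$; or $0\le t_1\le s-\tau/2$ and $\mathfrak e(v)=v(t_1)$.

If not, there is a sequence of data with $S\to\infty$ along which $\|v\|_{L^\infty}=|v(t_*)|=1$ and the bracket tends to $0$. In the variable $\sigma=S(t-t_*)$, a subsequence converges locally uniformly to a bounded nonzero solution of a limit equation $v'=A_\infty v$. There are four possibilities.
\begin{itemize}
\item $S(t_*+r)$ stays bounded. Then $A_\infty$ is the constant matrix of a saddle on a right half-line, and $v$ starts on the unstable line. So $v$ is unbounded.
\item $S(t_*+r)\to\infty$ and $S(t_*-s)\to-\infty$. Then $A_\infty$ is constant and hyperbolic, either on $\R$ or on a left half-line at whose endpoint $v$ vanishes. So $v=0$.
\item $S(t_*-s)$ stays bounded. Up to a translation, the limit is the linearization along an orbit $\Gamma$. Its solutions that are bounded at $-\infty$ are the multiples of $\Gamma'$. As $\pa_yW\cdot\Gamma'<0$, the condition $\mathfrak e(v)=0$ gives $v=0$.
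\item $S(t_*-s)\to+\infty$. Then $A_\infty$ is constant and stable, and $v$ is bounded at $-\infty$. So $v=0$.
\end{itemize}
Each case is contradictory, and \eqref{fast} is proved.

\emph{Step 2: existence.} Consider the linearization of \eqref{ODE} and \eqref{BC} at any point within $O(S^{-1/2})$ of $(\bar y,\bar b)$. Call its unknowns $(v,\beta)$, with $\beta(-r)=0$, and let $|g|_\lambda=\sup e^{-\lambda t}|g|$. For $1\le\lambda\le S^{1/2}$ we may apply \eqref{fast} to $e^{-\lambda t}v$, since the weight changes $A$ only by $\lambda/S$. Integrating the slow equation as well, we get
\begin{equation}\label{weighted}
|v|_\lambda\le C|\beta|_\lambda+C\mathcal D,\qquad|\beta|_\lambda\le C\lambda^{-1}\big(|v|_\lambda+|\beta|_\lambda\big)+\mathcal D .
\end{equation}
Here $\mathcal D$ is the sum of the $L^\infty$ norm of the fast source, the $L^1$ norm of the slow source and the boundary data, all weighted by $e^{-\lambda t}$. With $\lambda$ a large constant, this bounds $(v,\beta)$ by the data, uniformly in $S$. The linear problem is thus injective, and by counting conditions it is invertible.

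The contraction principle now gives a solution of \eqref{ODE} and \eqref{BC} within $CS^{-1/2}$ of $(\bar y,\bar b)$, unique in a ball of fixed radius. By the implicit function theorem it is smooth in $s$. This proves (a).

\emph{Step 3: proof of} (b). Let $Z=\pa_s+\psi(t)\pa_t$, where $\psi=0$ near $-r$, $\psi=1$ for $t\ge-r+\tau$, and $\|\psi\|_i\le C\Omega^i$. We have $\pa_tZ^i=(Z+\dot\psi)^i\pa_t$. Also $Z=\pa_s$ at $t=-r$, and $Z$ is tangent to the line $t=s$. So if the lower derivatives obey $|Z^j(y,b)|\le C\Omega^j$, then $Z^i(y,b)$ solves the linearized problem with data $O(\Omega^i)$. Step 2 and induction give (b).

\emph{Step 4: proof of} (c). On $[-r,r]$ the two members solve the same equations with the same conditions at $-r$. Their difference $(v,\beta)$ solves a homogeneous linear system, whose coefficients are averages of the linearized ones. If $s=s'\le r-\tau$, the condition at $s$ is homogeneous too, and \eqref{weighted} on $[-r,r]$ gives $(v,\beta)=0$. Otherwise let $t_1=r-\frac32\tau$. On $[-r,t_1]$ both solutions are within $CS^{-1/2}$ of $(y_-,\bar b)$. We use the second case of \eqref{fast} and take $\lambda=S^{1/2}$ in \eqref{weighted}. The only datum is $v(t_1)$, so $|v|+|\beta|\le Ce^{-S^{1/2}(t_1-t)}$. Since $\tau\ge S^{-1/20}$, (c) follows.
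\end{proof}

We now insert many switches whose falling times have a given distribution. Put $\va_S=\exp(-S^{1/5})$.

\begin{Lemma}\label{insert}
Assume \eqref{H}. Let $\rho$ be $r$-balanced and supported in $I_{r-3\tau}$, with $\|\rho\|_i\le M\Omega^i$ for $i<m$, where $M\le S^{1/4}$. Then the restriction of $z$ to $I_{r-3\tau}$ has a laminate whose leaves $z'=(F',\Sigma')$ are of three kinds:
\begin{enumerate}
\item[(i)] exact states with $\|F'\|_1\le CS^{3/2}$, of total weight at most $CM/S$;
\item[(ii)] states with $\|z'\|_m\le S^C$, of total weight at most $\va_S$;
\item[(iii)] one state $z^*$, with $\|z^*\|_m\le S^2\Omega^m$ and
\begin{equation}\label{newR}
\Big\|R(z^*)-R+\int\bar\Theta(\cdot,s)\rho(s)\,ds\Big\|_0\le CMS^{-1/2}+\va_S .
\end{equation}
\end{enumerate}
The leaves in \emph{(ii)} and \emph{(iii)} satisfy $\|F'-F\|_1\le CMS^{-1/2}+\va_S$.
\end{Lemma}

\begin{proof}
Let $\ell=\lceil\exp S^{1/4}\rceil$, $\bar M=\int\rho$ and $\phi=\bar M/S\le CM/S$. For $1\le i\le\ell$, let $s_i^\al$ be the first time at which $\int_{-\infty}^s\rho^\al=i\bar M/\ell$. Because $\rho$ is balanced, for each $i$ the times $s_i^\al$ either all coincide and are at most $r-\tau$, or all exceed $r-\tau$.

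\emph{Step 1: making the members agree.} Fix $i$, and let $(\eta^\al,\zeta^\al,b^\al)$ be the solutions of Lemma \ref{fall} with falling times $s_i^\al$. They need not form a family. Fix a member $\al_0$ and a cutoff $\chi$, equal to $1$ for $t\le r-3\tau$ and to $0$ for $t\ge r-2\tau$, with $\|\chi\|_j\le C_j\Omega^j$. Put
\[
\tilde\eta^\al=\chi\eta^{\al_0}+(1-\chi)\eta^\al .
\]
With this shear, let $(\tilde\zeta^\al,\tilde b^\al)$ solve \eqref{eqzeta} and \eqref{eqb} forward in time from the values of $(\zeta^{\al_0},b^{\al_0})$ at $t=-r$. The new functions do not depend on $\al$ for $t\le r-3\tau$.

By Lemma \ref{fall}(c), $|\tilde\eta-\eta|\le Ce^{-S^{1/3}}$. Equation \eqref{eqzeta} is the damped linear equation
\[
\mu|\xi'|^2\dot\zeta=-(1+Sb_1)\zeta+Sb_1\zeta_* .
\]
Hence $|\tilde\zeta-\zeta|(t)\le Ce^{-S^{1/3}}+C\sup_{[-r,t]}|\tilde b-b|$ as long as $\tilde b$ stays near $b$. Gronwall's inequality in \eqref{eqb} then shows that the new solution exists on $I_r$ and stays within $Ce^{-S^{1/3}}$ of the old one. Differentiating the equations, we find that the two differ by at most $S^Ce^{-S^{1/3}}$ in $C^{m+1}$.

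Let $\hat z_i\in\cZ_{r-3\tau}$ and $E_i$ be the state \eqref{hatz} and the stress of Lemma \ref{alg}, formed with the new functions. The old functions solve \eqref{eqeta}, so $\|E_i\|_m\le S^Ce^{-S^{1/3}}$.

\emph{Step 2: the laminate.} By Lemma \ref{alg}, the states $\hat z_i-E_i$ and
\[
z^{(j)}=\Big(1-\frac{j\phi}\ell\Big)^{-1}\Big(z-\frac\phi\ell\sum_{i\le j}(\hat z_i-E_i)\Big),\qquad0\le j\le\ell,
\]
are all $k$-compatible with $z=z^{(0)}$. For $j=1,\dots,\ell$ we perform three operations.
\begin{itemize}
\item We pass from $z^{(j-1)}$ to $z^{(j-1)}+E_j$ by Lemma \ref{shift}, with $\lambda=\ell^{-2}$.
\item We split this state into the $k$-compatible states $\hat z_j$ and $z^{(j)}+E_j$, and split $\hat z_j$ into its four exact leaves.
\item We pass from $z^{(j)}+E_j$ to $z^{(j)}$ by Lemma \ref{shift}, again with $\lambda=\ell^{-2}$.
\end{itemize}
The exact leaves have total weight at most $\phi$, and they satisfy (i) because $|\dot y|\le CS$. The leaves set aside by Lemma \ref{shift} have total weight at most $12/\ell\le\va_S$. They have the form $z^{(j)}+E'$ with $\|E'\|_m\le\ell^2S^Ce^{-S^{1/3}}\le1$, so they satisfy (ii). The remaining leaf is $z^*=z^{(\ell)}$.

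\emph{Step 3: estimates.} By \eqref{ODE} and Lemma \ref{fall}(b), the functions $\pa_t^j(y,b)$, $j\le m$, are Lipschitz in $s$ with constant $S^C$ when $t\in I_{r-3\tau}$. For any Lipschitz function $g$, the definition of the $s_i$ gives
\[
\Big|\frac{\bar M}\ell\sum_{i\le j}g(s_i)-\int_{-\infty}^{s_j}g\rho\,ds\Big|\le\frac{C\bar M}\ell\operatorname{Lip}g .
\]
So we may replace sums by integrals, and the new functions by the old ones, at the cost of errors $S^C/\ell\ll\va_S$ in $C^m$. We omit these errors from now on.

The deformation of $z^{(j)}$ is $F(\I+\eta^{(j)}\ot k)$, with
\[
\eta^{(j)}=-\frac1{(1-j\phi/\ell)S}\int_{-\infty}^{s_j}\eta\rho\,ds .
\]
By \eqref{ODE} and Lemma \ref{fall}(a), $|\pa_t\eta|\le C(S^{1/2}+Se^{-cS|t-s|})$. Hence $\|\eta^{(j)}\|_1\le CMS^{-1/2}$, which is the last assertion of the lemma.

Next we compute the residual of $z^*$. The terms of \eqref{expand} that are linear in the shear cancel in the mean, and we obtain
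\begin{equation}\label{Rstar}
(1-\phi)\Big(R(z^*)+\big((F\eta^{(\ell)})^{\ot2}\big)^\circ\Big)=R-\int\Theta\rho\,ds-\frac1S\int\big((G\zeta)^{\ot2}+(F\eta)^{\ot2}\big)^\circ\rho\,ds .
\end{equation}
Lemma \ref{fall}(a) gives $\int|\Theta-\bar\Theta|\rho\,ds\le CMS^{-1/2}$, and \eqref{newR} follows.

Finally, let $g$ be a smooth function of $(F,y,b)$. By \eqref{ODE} and Lemma \ref{fall}(b), $|(\pa_t+\pa_s)^j\pa_tg|\le CS\Omega^j$ for $j<m$. As $\rho$ has compact support, for $1\le i\le m$ we get
\[
\Big|\pa_t^i\int g\rho\,ds\Big|=\Big|\int(\pa_t+\pa_s)^{i-1}(\rho\,\pa_tg)\,ds\Big|\le CMS\Omega^{i-1}.
\]
Only one power of $S$ is lost, whatever the value of $i$. Applied to $\eta^{(\ell)}$ and to \eqref{Rstar}, this gives $\|z^*\|_m\le C(S^{1/2}+MS+M^2)\Omega^m\le S^2\Omega^m$.
\end{proof}

\subsection{Removal of the residual}\label{sub33}
Fix $1\le p<\infty$ and let $N=80p+1$. For an integer $L\ge2$, let $J=J(L)$ and $D(L)=3J+1$, and fix an integer
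\[
m=m(L)>(N+1)(N+1+80J).
\]
Let $\om_0(L)$ be sufficiently large. We say that a state has \emph{type} $(L,\om,\de)$ if $\om\ge\om_0(L)$, $\om^{-N-1}\le\de\le\om$, and
\begin{equation}\label{type}
\|F\|_1<L-\om^{-1},\qquad\|R\|_0<\de,\qquad\|z\|_m<\om^m .
\end{equation}
The \emph{price} of this type is $\de\om^N$.

\begin{Lemma}\label{step}
Let $z\in\cZ_r$ have type $(L,\om,\de)$, with $r>D/\om$. Then its restriction to $I_{r-D/\om}$ has a laminate with $\sum_i\pi_i\|F_i-F\|_1^p\le\de\om^N$. Each leaf is either exact or has a type $(L,\om_i,\de_i)$ with $\om_i\ge2\om$, and the leaves of the second sort satisfy
\[
\sum\pi_i\de_i\om_i^N\le\tfrac12\de\om^N .
\]
\end{Lemma}

\begin{proof}
Set
\[
S=\om^{40},\quad\tau=\om^{-1},\quad M=\de\om^5,\quad r_j=r-3j\tau,\quad\Omega_j=\om^{1+(N+1+80j)/m},\quad\om'=\om^{1+1/(N+1)} .
\]
Then $\Omega_j^m=S^2\Omega_{j-1}^m$, $\Omega_J<\om'\le S^{1/20}$, $M\le S^{1/4}$ and $\|R\|_m\le\de\Omega_0^m$. Apply Lemma \ref{dens} with $\Omega_0$, with $r'=r_J$, and with starting time $-r_{j-1}$ for the $j$-th frame. We obtain functions $\rho_j$ with $\|\rho_j\|_i\le M\Omega_0^i$ for $i<m$.

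Let $z^0=z$. For $j=1,\dots,J$, apply Lemma \ref{insert} to $z^{j-1}\in\cZ_{r_{j-1}}$ with the $j$-th frame, $\rho_j$ and $\Omega_{j-1}$, and let $z^j$ be the leaf (iii). Since $\de\ge\om^{-N-1}$, the term $\va_S$ is smaller than $MS^{-1/2}=\de\om^{-15}$. So all leaves of kinds (ii) and (iii) satisfy
\begin{equation}\label{close}
\|F'-F\|_1\le C\de\om^{-15}\le\de\om^{-3}\le\om^{-2}.
\end{equation}
Also $\|R(z^j)\|_0\le\de+CM\le S^{1/2}$ and $\|z^j\|_m\le\Omega_j^m$. Thus \eqref{H} holds at every step.

The limit stress formed with $z^{j-1}$ differs from the one formed with $z$ by at most $CMS^{-1/2}$. Summing \eqref{newR} and using \eqref{represent}, we find on $I_{r-D/\om}$ that
\[
\|R(z^J)\|_0\le C(1+M)MS^{-1/2}\le C\de\om^{-9}<\de/\om .
\]
Hence $z^J$ has type $(L,\om',\de/\om)$, whose price is $\om^{-1/(N+1)}\de\om^N\le\frac14\de\om^N$.

The leaves of kind (ii) have type $(L,S^{C_1},S^{C_1})$ for some constant $C_1\ge1$. Their total weighted price is at most $J\va_SS^{C_1(N+1)}\le\frac14\om^{-1}\le\frac14\de\om^N$.

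The exact leaves have total weight at most $CM/S\le\de$ and satisfy $\|F'-F\|_1\le S^2$. Together with \eqref{close}, this gives $\sum\pi_i\|F_i-F\|_1^p\le\de\om^{80p}+\de\le\de\om^N$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{key}}]
Let $\cC_r(z)$ be the infimum of the prices of those types $(L,\om,\de)$ of $z$ for which $\om\ge4D(L)/r$. Every state has such a type: take $L$ large, and then $\om=\de$ large. The conditions \eqref{type} are open, so $\cC_r$ is upper semicontinuous. For an exact state we may take $\de=\om^{-N-1}$ and let $\om\to\infty$. Since also $\de^2\le\de\om^N$, (i) follows.

For (ii), start from such a type with price less than $c$. Apply Lemma \ref{step} to $z$, then to all leaves of the second sort, and so on for $l\ge1$ generations. The frequency at least doubles each time, so along any branch $r$ decreases by less than $2D/\om\le r/2$. The last leaves have frequency at least $4D/(r/2)$, and restriction to $I_{r/2}$ preserves their types. Therefore $\sum\pi_i\cC_{r/2}(z_i)\le2^{-l}c$, which is less than $\va$ for large $l$. By Minkowski's inequality,
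\[
\Big(\sum_i\pi_i\|F_i-F\|_1^p\Big)^{1/p}\le\sum_{j\ge0}(2^{-j}c)^{1/p}. \qedhere
\]
\end{proof}

\subsection{Construction of the solutions}

\begin{Lemma}\label{outer}
Let a motion on $I_r$ satisfy $\int_U\cC_r(z(a))\,da<c$, where $U$ is bounded and open, and let $\va>0$. Then its restriction to $I_{r/2}$ has a modification in $U$ with
\[
\|u'-u\|_{L^\infty}\le\va,\qquad\int_U\cC_{r/2}(z'(a))\,da<\va,\qquad\int_U\|\na X'(\cdot,a)-\na X(\cdot,a)\|_1^p\,da\le3C_p\,c .
\]
\end{Lemma}

\begin{proof}
By upper semicontinuity there is $g\in C(\overline U)$ with $g(a)>\cC_r(z(a))$ and $\int_Ug<c$. For $z'=(F',\Sigma')\in\cZ_{r/2}$ put
\[
\Phi(a,z')=\|F'-\na X(\cdot,a)\|_1^p+4C_pc\,\va^{-1}\cC_{r/2}(z').
\]
For each $a_0\in\overline U$, Proposition \ref{key} gives a laminate such that $\sum\pi_i\Phi(a,z_i[z(a)])<2C_pg(a)$ at $a=a_0$. The inequality persists in a ball around $a_0$, and finitely many such balls cover $\overline U$. Up to a null set, $U$ is therefore a finite disjoint union of open sets, on each of which a single laminate works. Applying Lemma \ref{local} on each of them, we get $\int_U\Phi(a,z'(a))\,da\le3C_pc$.
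\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th1}}]
We may assume $p>3$. We use Proposition \ref{key} and Lemma \ref{outer} with the exponent $3p$.

\emph{Step 1: the initial motion.} By \eqref{struct}, the columns of $\bar F(0)$ are commuting vector fields, so $\bar F(0)^{-1}=\na\bar Y$ for some map $\bar Y$. As $\bar F(0)$ is bounded, $\bar Y$ is a diffeomorphism by Hadamard's theorem. Let $r_0=\min\{1,T/2\}$, and extend $\bar u$ to a smooth, bounded, divergence-free field on $I_{r_0}$. Let $X_0$ be its flow with $X_0(0)=\bar Y^{-1}$, and choose $\Sigma$ so that every particle is exact. This is a motion with one member, and its force is a gradient on $[0,T]$. Put $U=\bar Y(B)$. Every modification in $U$ maps $U$ onto $B_t$.

\emph{Step 2: iteration and branching.} Let $r_l=2^{-l}r_0$ and $c_l=2^{-l}c_0$, where $c_0>0$ is small. Suppose we have a motion on $I_{r_l}$, indexed by $\{0,1\}^l$, with $\int_U\cC_{r_l}(z(a))\,da<c_l$. This holds for $l=0$.

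Choose a nonzero smooth divergence-free field $V_l$ with compact support in $\{r_l<t<2r_l,\ x\in B_t\}$. Replace each member by two. The first is the member itself. The second is given by \eqref{modif} with $K=0$ and $V=\sigma V_l$, its flow being unchanged for $t\le r_l$. As $\sigma\to0$, the new states converge, uniformly in $a$, to the old ones with each member repeated. By upper semicontinuity and Fatou's lemma, the integral of $\cC_{r_l}$ is still less than $c_l$ for small $\sigma>0$. We also take $\sigma$ so small that $\na X$ changes by at most $c_l$ in $L^{3p}(U;C^1)$, and that
\[
d_l:=\|\sigma\Delta V_l\|_{L^\infty}\le d_{l-1}/10,\qquad\text{where }d_{-1}=c_0 .
\]
Then we apply Lemma \ref{outer} with $\va=\min\{c_{l+1},d_l/10\}$. This gives the motion of stage $l+1$.

\emph{Step 3: passage to the limit.} A sequence in $\{0,1\}^{\mathbb N}$ selects a member $(X_l,u_l,F_l,R_l)$ at each stage. The gradients $\na X_l$ form a Cauchy sequence in $L^{3p}(U;C^1([0,T]))$, and $X_l=X_0$ outside $U$. So $X_l-X_0\to X-X_0$ in $C^1([0,T];W^{1,3p})$, and hence uniformly. The velocities $u_l$ converge uniformly to some $u$.

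The inverse maps $Y_l$ satisfy $|\na Y_l|\circ X_l\le C|\na X_l|^{n-1}$. By Morrey's inequality they are equicontinuous in $x$, uniformly in $t$. Since $Y_l\circ X_{l'}-Y_{l'}\circ X_{l'}=Y_l\circ X_{l'}-Y_l\circ X_l$, they converge uniformly to a limit $Y$. Thus $X(t)$ is a measure-preserving homeomorphism with inverse $Y(t)$.

If $g_l\to g$ in $C([0,T];L^p(U))$, then, after extension by zero, $g_l\circ Y_l\to g\circ Y$ in $C([0,T];L^p)$. To see this, approximate $g$ by a continuous function and use that the maps preserve measure. We apply this to
\[
F_l\circ X_l=\na X_l,\qquad\na u_l\circ X_l=\pa_t\na X_l\,(\operatorname{cof}\na X_l)^\top .
\]
It follows that $(u_l-\bar u,F_l-\bar F)$ converges in $C([0,T];W^{1,p}\times L^p)$ to a limit $(u-\bar u,F-\bar F)$, and that (iii) holds. As $c_0\to0$, $X-X_0$ tends to $0$ in $C^1([0,T];W^{1,3p})$, uniformly over all sequences. So (i) holds when $c_0$ is small.

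By Proposition \ref{key}(i), $\sup_t\|R_l(t)\|_{L^2}^2\le c_l\to0$. We can therefore pass to the limit in \eqref{approx}, in the equation for $F_l$, and in \eqref{struct}. The smooth pair $(u_l,F_l)$ satisfies \eqref{energy} with the additional term $-2\int_0^t\!\int R_l:\na u_l$ on the right. This term tends to $0$ and all other terms converge, which gives (ii).

\emph{Step 4: the solutions are distinct.} At every stage all members coincide at $t=0$, so all the limits have the same initial datum. Suppose that two sequences separate in the passage from stage $l$ to stage $l+1$. On the time interval $(r_l,2r_l)$, their velocities differ in $L^\infty$ by at least
\[
d_l-2\Big(\frac{d_l}{10}+\frac{11}{10}\sum_{j>l}d_j\Big)\ge\frac{d_l}2>0 .
\]
So different sequences give different solutions. If $2r_l\le t_0$, the sequences with the same first $l$ digits give solutions that are pairwise distinct on $[0,t_0]$.
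\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th2}}]
Choose $r_0\le1$ so that all $V^\al$ vanish for $t\le r_0$. Let $X^\al$ be the flow of $v^\al$ from the identity, and let $\Sigma^\al=(V^\al_t+v^\al\ot v^\al)^\circ$. This is a motion on $I_{r_0}$ whose force is a gradient and whose particles are exact outside $U=B$. The integral $\int_U\cC_{r_0}(z(a))\,da$ is finite, because the integrand is upper semicontinuous on $\overline U$. Apply Lemma \ref{outer} repeatedly, with tolerance $2^{-l-2}\va$ at stage $l\ge0$ and without branching. Step 3 of the preceding proof yields the required solutions.
\end{proof}

\section{Uniqueness Criterion}\label{sec4}

We may assume that $p<\infty$, and we put $\vartheta=n/(2p)<\frac12$. In this section constants depend on the solutions.

\begin{Lemma}\label{reg}
Let $(u,F)$ be a Leray--Hopf solution satisfying \eqref{class}. Then $u\in L^2(0,T;L^\infty)$, and
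\begin{equation}\label{expint}
|\na u|+|P|\le g_0(t,x)+g_1(t),
\end{equation}
where $\sup_t\|g_0(t)\|_{L^q}\le Cq$ for $2\le q<\infty$ and $\int_0^T(g_1+tg_1^2)\,dt<\infty$. On a short interval $[0,t_1]$ the flow $X$ of $u$, with $X(0)=\mathrm{id}$, is uniformly bi-Lipschitz, and $\na X=(F\circ X)F_0^{-1}$.
\end{Lemma}

\begin{proof}
Let $Q=FF^\top-\I\in L^\infty(0,T;L^2\cap L^\infty)$. We have
\begin{equation}\label{Duh}
u=e^{\mu t\Delta}u_0+\int_0^te^{\mu(t-s)\Delta}\cP\diver(Q-u\ot u)\,ds,\qquad P=\Delta^{-1}\diver\diver(Q-u\ot u).
\end{equation}
Since $p>n$, finitely many applications of the heat kernel bounds on subintervals of $[t/2,t]$ give
\[
\|u(t)\|_{L^\infty}\le Ct^{-\vartheta},\qquad\|u(t)\|_{C^\beta}\le Ct^{-\vartheta-\beta/2}\quad(0<\beta<1).
\]
Fix $\beta$ with $2\vartheta+\beta/2<1$. Then $\|u\ot u\|_{C^\beta\cap L^2}\le Ct^{-2\vartheta-\beta/2}$. The contributions of $u_0$ and $u\ot u$ to $|\na u|+|P|$ are therefore at most $C(t^{-1/2-\vartheta}+t^{-2\vartheta-\beta/2})$, and we put them in $g_1$.

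Let $\mathcal R=-(\mu\Delta)^{-1}\na\cP\diver$. After an integration by parts in $s$, the contribution of $Q$ to $\na u$ is
\[
\mathcal RQ(t)-e^{\mu t\Delta}\mathcal RQ(0)-\int_0^te^{\mu(t-s)\Delta}\mathcal R\,\pa_sQ\,ds .
\]
By renormalization \cite{DL}, $\pa_sQ=-\pa_j(u_jQ)+2\sym(\na u\,FF^\top)$. So the last two terms are bounded by
\[
Ct^{-\vartheta}+C\int_0^t\Big((t-s)^{-1/2-\vartheta}+(t-s)^{-n/4}\|\na u(s)\|_{L^2}\Big)ds .
\]
This function belongs to $L^2(0,T)$, and we put it in $g_1$ too. There remain $\mathcal RQ$ and $\Delta^{-1}\diver\diver Q$. They form $g_0$, because Calder\'on--Zygmund operators have norm $O(q)$ on $L^q$ for $q\ge2$.

By \eqref{expint}, $u$ is log-Lipschitz with a constant that is integrable in time. Hence it has a flow $X$ of measure-preserving homeomorphisms, which is the uniform limit of the flows $X^\va$ of the mollified fields $u^\va$. Let $g_0^\va$ be the mollification of $g_0$. By Jensen's inequality,
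\[
|\na X^\va(t)|^2\le\frac Ct\int_0^t\exp\big(2t\,g_0^\va(s,X^\va(s))\big)\,ds .
\]
For $t\le t_1$ small, the right side is bounded in $L^1_{\rm loc}$. Since $\na u^\va\circ X^\va\to\na u\circ X$ strongly in $L^2$, the weak limit $\na X$ solves $\dot M=(\na u\circ X)M$ for almost every label. By \cite{DL}, $F\circ X$ solves the same equation. Thus $\na X=(F\circ X)F_0^{-1}$. This matrix is bounded and has determinant one, so the homeomorphism $X(t)$ is bi-Lipschitz.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th3}}]
Let $(u_i,F_i)$, $i=1,2$, be two such solutions, with flows $X_i$. It is enough to show that they agree for a short time. Indeed, they are weakly continuous, and the argument, which does not use the energy inequality, can be restarted at any time. Put
\[
\Phi=X_2\circ X_1^{-1},\qquad\tilde u=u_2\circ\Phi,\qquad w=u_1-\tilde u,\qquad E=(\na\Phi)^{-1}-\I .
\]
By Lemma \ref{reg}, $\Phi$ is bi-Lipschitz and preserves measure. Moreover $F_2\circ\Phi=\na\Phi\,F_1$, $\na u_2\circ\Phi=\na\tilde u\,(\I+E)$ and $\Phi_t+u_1\cdot\na\Phi=\tilde u$. Changing variables in the weak form of the equation for $u_2$, we obtain
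\[
\tilde u_t+u_1\cdot\na\tilde u=\diver\Big(\big((\mu\na u_2+Q_2-P_2\I)\circ\Phi\big)(\I+E)^\top\Big).
\]
Let $g=1+g_0\circ\Phi+g_1$, with $g_0$ and $g_1$ taken from \eqref{expint} for the second solution. Subtracting from the equation for $u_1$, we get
\begin{equation}\label{diff}
w_t+u_1\cdot\na w-\mu\Delta w+\na(P_1-P_2\circ\Phi)=\diver\mathcal E,\qquad|\mathcal E|+|\diver w|\le Cg|E| .
\end{equation}
Here $\mathcal E$ and $w\ot u_1$ belong to $L^2_{t,x}$, so $\pa_t\cP w\in L^2_tH^{-1}$, and we may test \eqref{diff} with $\cP w$. Using $\int(u_1\cdot\na\cP w)\cdot\cP w=0$ and $\|\na(w-\cP w)\|_{L^2}=\|\diver w\|_{L^2}$, we find
\[
\frac d{dt}\|\cP w\|_{L^2}^2+\mu\|\na w\|_{L^2}^2\le C\|gE\|_{L^2}^2+\|u_1\|_{L^\infty}^2\|\cP w\|_{L^2}^2 .
\]
As $w(0)=0$, Gronwall's inequality gives
\begin{equation}\label{Hbound}
H(t):=\int_0^t\|\na w\|_{L^2}^2\,ds\le C\int_0^t\|gE\|_{L^2}^2\,ds .
\end{equation}

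Let $e(t)=\int_0^t\|\na w\|_{L^2}\,ds$, and shorten the interval so that $e$ is small. From $\pa_t(X_1-X_2)=w\circ X_1$ we get $\|E\|_{L^2}\le Ce$. Since $E$ is bounded, H\"older's inequality yields $\|(g_0\circ\Phi)E\|_{L^2}\le Cq\,e^{1-2/q}$. Choose $q=|\log e|$ and use $e^2\le tH$. Then \eqref{Hbound} becomes
\[
H(t)\le CK(t)+C\int_0^ts\,g_1^2H\,ds,\qquad K(t):=\int_0^te^2|\log e|^2\,ds .
\]
Hence $H\le CK$. By the Cauchy--Schwarz inequality,
\[
\tfrac12e^2|\log e|\le\int_0^t\dot e\,e\,|\log e|\,ds\le\sqrt{HK}\le CK .
\]
Because $e$ is small and nondecreasing, we also have $K\le e$, so $|\log e|\le|\log K|$. Therefore
\[
\dot K=e^2|\log e|^2\le CK|\log K|,\qquad K(0)=0 .
\]
Osgood's lemma gives $K=0$. Thus $w=0$ and $X_1=X_2$, whence $u_1=u_2$ and $F_1=F_2$.
\end{proof}

\end{document}
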